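# The communication complexity of leading eigenvectors and linear systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties hold the summands of a $d\times d$ positive semidefinite matrix $A$. They want its leading eigenvector, or the solution of $Ax=b$, to accuracy $\varepsilon$. Let $\kappa$ be the inverse eigengap or the condition number, and let $L=\sqrt\kappa\ln(1/\varepsilon)$. For $d\ge \mathrm{poly}(L)$, we prove that every randomized protocol communicates $\Omega(dL)$ bits. It also needs $\Omega(L)$ rounds unless it communicates $d^2/\mathrm{poly}(L)$ bits. Nothing is assumed about the form of the messages. We give protocols that match the $dL$ bits and $L$ rounds up to constant factors, for linear systems at every accuracy in this range and for eigenvectors when $\varepsilon\le d^{-\Omega(1)}$. This answers questions of Arjevani and Shamir and of Korhonen and Alistarh in this regime. It also shows that neither coordinate-wise access nor nearly quadratic streaming memory improves the worst-case $\sqrt\kappa$ rate of Krylov methods.

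## 1. Introduction

Wang, Wang, Garber and Srebro [1] asked whether steps finer than a matrix–vector product can find the leading eigenvector faster than the Lanczos method. Their coordinate-wise method is faster on favourable matrices. In the worst case it uses $\tilde O(d\sqrt\kappa)$ row–vector products, as Lanczos does. We show that this cost is inherent: $\Omega(d\sqrt\kappa)$ bits must pass between the two halves of the matrix, however each half is processed.

### The model

Alice holds $A_1\succeq0$ and Bob holds $A_2\succeq0$, with $A=A_1+A_2\preceq I_d$. We study two problems.

- **LS$(d,\kappa,\varepsilon)$.** Here $A\succeq I/\kappa$ and $b$ is public. Output $\hat x$ with $\|\hat x-A^{-1}b\|\le\varepsilon\|A^{-1}b\|$.
- **EV$(d,\kappa,\varepsilon)$.** Here $\lambda_1(A)-\lambda_2(A)\ge1/\kappa$. Output $w$ with $\sin\angle(w,p_1)\le\varepsilon$, where $p_1$ is the leading eigenvector.

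The parties share randomness and may compute arbitrary measurable functions. One designated party produces the output, and may use its own input to do so. A *message* is a maximal run of bits sent by one party. Costs are worst-case.

### Previous results

**Bits.** Tsitsiklis and Luo [2] proved an $\Omega(d\log(1/\varepsilon))$ bound for minimizing a sum of two convex quadratics. Korhonen and Alistarh [3] extended it to randomized protocols with many parties. These bounds do not grow with $\kappa$. The authors of [3] leave that dependence open and suggest that it may be quite small. Bounds of $\Omega(d^2)$ are known for solving systems exactly with unrestricted conditioning [4], and for one-pass streaming [5].

**Rounds.** Arjevani and Shamir [6] proved that $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds are needed by algorithms obeying a linear-span condition. Without that condition they could treat one round. They posed assumption-free bounds for several rounds as an open problem.

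**Queries.** With matrix–vector queries, $\Omega(\sqrt\kappa\log d)$ are needed for eigenvectors [7], and $\Omega(\sqrt\kappa\log(1/\varepsilon))$ for linear systems [9], improving on [8]. Kacham and Woodruff [10] prove nearly logarithmic round bounds for general linear measurements. Dorn et al. [11] show that minimizing a quadratic takes $\Omega(d\min\{d,\sqrt\kappa\})$ function values. All these queries are linear in the matrix. They do not cover a party that factors, inverts or diagonalizes its share.

To my knowledge, no lower bound for unrestricted protocols was known to grow with $\kappa$.

### New results

**Theorem 1.** There are absolute constants $c,K>0$ such that the following holds. Let $\kappa\ge K$, $0<\varepsilon\le1/10$, $L=\sqrt\kappa\ln(1/\varepsilon)$ and $d\ge KL^9$. Consider a randomized protocol that solves LS$(d,\kappa,\varepsilon)$, or EV$(d,\kappa,\varepsilon)$, with probability at least $1/10$.

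- (a) It communicates at least $c\,dL$ bits, whatever the number of messages.
- (b) If it communicates at most $c\,d^2/L^8$ bits, it uses at least $cL$ messages.

**Theorem 2.** For all $d\ge 2$, $\kappa\ge1$ and $\varepsilon\le1/10$:

- LS can be solved with $O(dL)$ bits in $O(L)$ messages.
- EV can be solved with probability $9/10$ using $O(dL')$ bits in $O(L')$ messages, where $L'=\sqrt\kappa\ln(d/\varepsilon)$.

In the range of Theorem 1, the communication complexity of LS is therefore
$$\Theta\big(d\sqrt\kappa\,\log(1/\varepsilon)\big)\ \text{bits}.$$
The same holds for EV when $\varepsilon\le d^{-\Omega(1)}$. Theorem 1 is the main contribution. Theorem 2 removes logarithmic factors from standard upper bounds; compare the compressed accelerated method of [12].

**Corollary 3.** In the range of Theorem 1, the following hold for both problems.

- (a) An algorithm that streams the rows of $A$ and has at most $d^2/L^9$ bits of memory needs $\Omega(L)$ passes. The same holds if it streams the rows of a data matrix $X$ with $X^\top X=A$.
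- (b) Suppose each adaptive query returns $w$ bits computed in any way from one row of $A$. Then $\Omega(dL/w)$ queries are needed.

With $\varepsilon=1/d$ and $w=O(\log d)$, part (b) gives $\Omega(d\sqrt\kappa)$ coordinate steps. So at logarithmic precision, the accelerated method of [1] is worst-case optimal up to logarithmic factors.

### Method

The hard instance hides a chain of Nesterov's type, split between the parties as in [6], inside two random rotations. Solving it requires a continuous form of pointer chasing [13].

We measure by a number $q_j^t$ how well the transcript at time $t$ predicts the $j$th vector of the chain. We then show that a block of $cd$ bits can raise $q_j^t$ only in proportion to the drop $q_j-q_{j+1}$. Knowledge therefore travels along the chain at bounded speed.

To keep posterior covariances small, we let the predictor see a weak Gaussian observation. This device comes from stochastic localization; see [14].

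Information is measured in nats, and $\langle X,Y\rangle=\operatorname{tr}X^\top Y$ for matrices.

## 2. Chasing a vector through two rotations

Let $U,V$ be independent Haar matrices in $O(n)$, held by Alice and Bob respectively. Put $W_j=U$ for odd $j$ and $W_j=V$ for even $j$. Define
$$x_0=e_1,\qquad x_j=W_jx_{j-1}.$$

**Theorem 4.** Let $48\le M\le n/2$. Consider a deterministic protocol with at most $C$ bits such that either

- (i) $C\le2^{-14}Mn$, or
- (ii) it uses fewer than $M$ messages.

Put $\eta=(M/n+12C/n^2)^{1/4}$. Let $v$, with $\|v\|\le1$, be any function of the transcript, of $x_0,\dots,x_{M-1}$, and of $W_{M+1}$. Then
$$\mathbb E\langle v,x_M\rangle^2\le3e^{-M/60}+210M\eta .$$

We may assume $\eta\le1$. Set $R=M+12C/n$ and $\tau=\sqrt{Rn}\ge2$, so that
$$\tau/n=R/\tau=\eta^2 .$$

### 2.1 The progress measure

Cut the transcript into $T$ phases, some possibly empty.

- In case (i), take $T=\lfloor M/40\rfloor$ blocks of $\lfloor n/96\rfloor$ bits. These cover the transcript.
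- In case (ii), take $T=M-1$ and let each phase be one message. The senders alternate.

Let $\Pi_t$ be the transcript of the first $t$ phases. For the analysis only, draw independent $g_j\sim N(0,I_n)$ and put $z_j=\sqrt\tau\,x_j+g_j$. Define
$$m_j^t=\mathbb E[x_j\mid x_0,\dots,x_{j-1},z_j,\Pi_t],\qquad q_j^t=\mathbb E\|m_j^t\|^2\in[0,1].$$

Fix $1\le j\le M$ and abbreviate
$$x=x_j,\quad W=W_{j+1},\quad z=z_j,\quad z'=z_{j+1},\quad m^t=m_j^t,\quad \xi^t=x-m^t,$$
$$\mathcal P=(x_0,\dots,x_{j-1}),\qquad \mathcal G_t=(\mathcal P,\Pi_t).$$

Each $x_i$ is the image of an already known vector under one of the two matrices. By induction, $U$ and $V$ are independent given $\mathcal P$. Each is then determined on a known subspace of dimension at most $M$, and is a Haar isometry between the orthogonal complements of that subspace and of its image.

Each event $\{\Pi_t=\pi\}$ is a product set, so conditioning on it preserves independence. Since $x$ is a function of $\mathcal P$ and the matrix other than $W$,
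$$W\text{ and }(x,z)\text{ are independent given }\mathcal G_t. \tag{1}$$

In every direction, the posterior mean $m^t$ has no larger mean squared error than the estimator $z/\sqrt\tau$. Together with (1), this gives
$$\mathbb E[\xi^t\xi^{t\top}\mid\mathcal G_t,W]\preceq I/\tau. \tag{2}$$

### 2.2 Two information inequalities

**Lemma 5.** If $O$ is Haar on $O(m)$ and $Y$ is any random variable, then
$$\mathbb E\|\mathbb E[O\mid Y]\|_F^2\le 6\,I(O;Y)/m .$$

*Proof.* We use the classical comparison with a standard Gaussian matrix $G$. In the polar decomposition $G=OS$, the factors are independent, $O$ is Haar, and $\mathbb ES=\alpha I$.

We have $\mathbb E\operatorname{tr}S^2=m^2$ and $\mathbb E\operatorname{tr}S^4=m^2(2m+1)\le3m^3$. Hölder's inequality gives $m^6\le(\alpha m)^2\cdot3m^3$, so $\alpha^2\ge m/3$. By Jensen's inequality, for every matrix $B$,
$$\mathbb Ee^{\langle B,O\rangle}\le\mathbb Ee^{\langle B,G\rangle/\alpha}\le e^{3\|B\|_F^2/(2m)}.$$

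For any law $\mu$ on $O(m)$, the variational formula for relative entropy now gives
$$\langle B,\mathbb E_\mu O\rangle\le \mathrm{KL}(\mu\,\|\,\mathrm{Haar})+3\|B\|_F^2/(2m).$$
Take $B=(m/3)\mathbb E_\mu O$, and average over the posterior laws $\mu$ of $O$ given $Y$. ∎

Apply Lemma 5, conditionally on $\mathcal P$, to the undetermined part of $W$. That part has dimension at least $n/2$, and the determined part has squared Frobenius norm at most $M$. Since $I(W;\Pi_t\mid\mathcal P)\le C$, every $Y$ satisfies
$$\mathbb E\|\mathbb E[W\mid\mathcal G_t,Y]\|_F^2\le R+\frac{12}{n}I(W;Y\mid\mathcal G_t). \tag{3}$$

The next lemma says that the existing transcript is of little use in predicting $Wa$ when $a$ is spread over many directions.

**Lemma 6.** Let $a$ be a function of $(\mathcal G_t,Y)$ with $\|a\|\le1$ and $\mathbb E[aa^\top\mid\mathcal G_t,W]\preceq\sigma I$, where $\sigma>0$. Then
$$\mathbb E\big\|\mathbb E[W\mid\mathcal G_t,Y]\,a\big\|^2\le2R\sigma+\frac{24}nI(W;Y\mid\mathcal G_t).$$

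*Proof.* Put $b=\mathbb E[W\mid\mathcal G_t,Y]a$, $s=\mathbb E\|b\|^2=\mathbb E\langle b,Wa\rangle$ and $\ell=I(W;Y\mid\mathcal G_t)$.

Let $N=\lceil1/\sigma\rceil$. Draw copies $Y_1,\dots,Y_N$ of $Y$ that are conditionally independent given $(\mathcal G_t,W)$. Let $a_i,b_i$ be the corresponding vectors, and put $Z=\sum_ib_ia_i^\top$.

Conditional independence gives $I(W;Y_1,\dots,Y_N\mid\mathcal G_t)\le N\ell$. Since $Z$ is a function of $(\mathcal G_t,Y_1,\dots,Y_N)$, Cauchy–Schwarz and (3) give
$$(Ns)^2=(\mathbb E\langle Z,W\rangle)^2\le\mathbb E\|Z\|_F^2\cdot(R+12N\ell/n).$$

Write $\mathbb E'$ for expectation given $(\mathcal G_t,W)$. For every matrix $F$,
$$(\mathbb E'\,b^\top Fa)^2\le\mathbb E'\|b\|^2\cdot\sigma\|F\|_F^2.$$
Hence $\|\mathbb E'ba^\top\|_F^2\le\sigma\mathbb E'\|b\|^2$. Separating diagonal and off-diagonal terms,
$$\mathbb E\|Z\|_F^2\le Ns+N(N-1)\sigma s\le2Ns.$$
It follows that $s\le2R/N+24\ell/n$. ∎

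### 2.3 Knowledge travels at bounded speed

**Lemma 7.** For $1\le j\le M$ and all $t$,
$$q_{j+1}^t\le q_j^t+15\eta. \tag{4}$$
In case (i) we also have
$$q_j^{t+1}-q_j^t\le4(q_j^t-q_{j+1}^t)+4(q_j^{t+1}-q_{j+1}^{t+1})+1000\eta. \tag{5}$$

*Proof.* Let $\mathcal F_t=(\mathcal G_t,x,z,z')$ and $\bar W_t=\mathbb E[W\mid\mathcal F_t]$. This matrix is a contraction. Given $x$, the variable $z$ is independent noise, so $m_{j+1}^t=\bar W_tx$.

**Step 1: proof of (4).** The relative entropy of $N(\sqrt\tau Wx,I)$ from $N(0,I)$ is $\tau/2$. With (1), this gives
$$I(W;x,z,z'\mid\mathcal G_t)\le\tau/2. \tag{6}$$
Apply Lemma 6 with $Y=(x,z,z')$ and $a=\xi^t/2$. By (2) we may take $\sigma=1/(4\tau)$. Thus
$$\mathbb E\|\bar W_t\xi^t\|^2\le2R/\tau+48\tau/n=50\eta^2.$$
Both $\bar W_tx$ and $\bar W_tm^t$ have norm at most 1. Therefore
$$\big|q_{j+1}^t-\mathbb E\|\bar W_tm^t\|^2\big|\le2\sqrt{50}\,\eta\le15\eta.$$
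Since $W$ is orthogonal and $\bar W_tm^t=\mathbb E[Wm^t\mid\mathcal F_t]$,
$$D_t:=\mathbb E\|(W-\bar W_t)m^t\|^2=q_j^t-\mathbb E\|\bar W_tm^t\|^2\le q_j^t-q_{j+1}^t+15\eta. \tag{7}$$
As $D_t\ge0$, this proves (4).

**Step 2: new knowledge of $x$ is spread out.** Put $h=m^{t+1}-m^t$. It is a martingale increment, so $\mathbb E\|h\|^2=q_j^{t+1}-q_j^t$.

By (1) at time $t+1$, we have $h=\mathbb E[\xi^t\mid\mathcal G_{t+1},z,W]$. Jensen's inequality and (2) give
$$\mathbb E[hh^\top\mid\mathcal G_t,W]\preceq I/\tau. \tag{8}$$

**Step 3: one block cannot reveal most of $Wh$.** Consider the $\mathcal F_{t+1}$-measurable event
$$\mathcal B=\{\|h\|^2\ge\eta\ \text{ and }\ \|\bar W_{t+1}h\|^2\ge\tfrac12\|h\|^2\},$$
and let $p$ be its probability.

Let $\Theta$ be the content of block $t+1$ on $\mathcal B$, and a dummy symbol otherwise. Its entropy given $\mathcal G_t$ is at most $1+pn/96$. Put $Y=(x,z,z',\Theta)$. By (6),
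$$I(W;Y\mid\mathcal G_t)\le\tau+pn/96.$$

The pair $(\mathcal G_t,Y)$ is a function of $\mathcal F_{t+1}$. It determines whether $\mathcal B$ holds, and on $\mathcal B$ it determines $\mathcal F_{t+1}$. So $\mathbb E[W\mid\mathcal G_t,Y]=\bar W_{t+1}$ on $\mathcal B$, and $a=\mathbf 1_{\mathcal B}\,h/\|h\|$ is a function of $(\mathcal G_t,Y)$.

By (8), Lemma 6 applies with $\sigma=1/(\tau\eta)$. It gives
$$\frac p2\le2\eta+24\eta^2+\frac p4,$$
so $p\le104\eta$. Since $\|h\|\le2$, we obtain
$$\mathbb E\|\bar W_{t+1}h\|^2\le\tfrac12\mathbb E\|h\|^2+\eta+4p.$$
Orthogonality of $W$ then yields
$$\mathbb E\|(W-\bar W_{t+1})h\|^2=\mathbb E\|h\|^2-\mathbb E\|\bar W_{t+1}h\|^2\ge\tfrac12\mathbb E\|h\|^2-417\eta. \tag{9}$$

**Step 4: proof of (5).** Further conditioning reduces mean squared error, so $\mathbb E\|(W-\bar W_{t+1})m^t\|^2\le D_t$. The left side of (9) is therefore at most $2D_t+2D_{t+1}$. Now apply (7) at times $t$ and $t+1$. ∎

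### 2.4 Proof of Theorem 4

Lemma 5 gives $q_1^0\le3\tau/n\le3\eta$. By (4), $q_j^0\le15j\eta$.

**Case (ii).** By (1), a message from the holder of $W_{j+1}$ does not change $m_j^t$. So each message leaves one of $q_j$ and $q_{j+1}$ unchanged. Either way, (4) gives $q_{j+1}^{t+1}\le q_j^t+15\eta$ for $j<M$. Hence $q_M^T\le15M\eta$.

**Case (i).** Put $F_j^t=\sum_{i=j}^Mq_i^t$. Summing (5) telescopes:
$$F_j^{t+1}-F_j^t\le4q_j^t+4q_j^{t+1}+1000M\eta.$$
For $j\ge5$, (4) gives $4q_j^t\le F_{j-4}^t-F_j^t+150\eta$ at every time $t$. Substituting,
$$F_j^{t+1}\le\tfrac12\big(F_{j-4}^t+F_{j-4}^{t+1}\big)+650M\eta.$$

We also have $F_1^t\le M$ and $F_j^0\le15M^2\eta$. Induction on $s$ shows that, for $1+4s\le M$,
$$F_{1+4s}^t\le2^t(3/4)^sM+15M^2\eta+650sM\eta.$$

Take $s=\lfloor M/8\rfloor$ and $t=T\le M/40$. The sum $F^T_{1+4s}$ has at least $M/2$ terms, and by (4) each is at least $q_M^T-15M\eta$. Therefore
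$$q_M^T\le2\cdot2^{M/40}(3/4)^{M/8-1}+208M\eta\le3e^{-M/60}+208M\eta.$$

**Conclusion.** Take $j=M$. The vector $v$ is a function of $(\mathcal G_T,W)$, and $\mathbb E[\xi^T\mid\mathcal G_T,z,W]=0$ by (1). Using (2),
$$\mathbb E\langle v,x_M\rangle^2=\mathbb E\langle v,m^T\rangle^2+\mathbb E\langle v,\xi^T\rangle^2\le q_M^T+1/\tau .$$
Finally $1/\tau\le\eta$, which proves the theorem. ∎

## 3. Proof of Theorem 1

### 3.1 The hard instances

Let $n=\lfloor d/4\rfloor$, $k=\sqrt{\kappa/8}$ and $r=1-1/k$. We may assume $k\ge100$. On $(\mathbb R^n)^4$ define the orthogonal map
$$Q(y_1,y_2,y_3,y_4)=(y_4,\,Uy_1,\,y_2,\,Vy_3).$$
Put $e=(e_1,0,0,0)$ and
$$H=(I-rQ)^\top(I-rQ),\qquad f=(I-rQ)^\top e=(e_1,0,0,-re_1),\qquad x^*=(I-rQ)^{-1}e.$$

The vector $f$ is public, and $k^{-2}I\preceq H\preceq4I$. Since $H=k^{-2}I+r(I-Q)^\top(I-Q)$, we can write $H=H_1+H_2$, where
$$y^\top H_1y=\frac{\|y\|^2}{2k^2}+r\|y_2-Uy_1\|^2+r\|y_3-y_2\|^2,$$
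$$y^\top H_2y=\frac{\|y\|^2}{2k^2}+r\|y_4-Vy_3\|^2+r\|y_1-y_4\|^2.$$
Alice knows $H_1$ and Bob knows $H_2$.

**For LS**, take $A_i=H_i/4$ and $b=f/4$. The promise holds, and $A^{-1}b=x^*$.

**For EV**, take $A_i=\frac12I-\frac18H_i+\frac1{16}ff^\top\succeq0$. Then $A=I-\frac18(H-ff^\top)$. The matrix
$$H-ff^\top=(I-rQ)^\top(I-ee^\top)(I-rQ)$$
is positive semidefinite, and its kernel is spanned by $x^*$. Its second smallest eigenvalue is at least $k^{-2}$, because its quadratic form agrees with that of $H$ on $f^\perp$. So $A$ has leading eigenvector $x^*/\|x^*\|$ and gap at least $1/\kappa$.

If $d>4n$, pad each $A_i$ with diagonal entries $1/2$ for LS and $0$ for EV, and pad $b$ with zeros.

In both problems, a successful output $w$ satisfies
$$\operatorname{dist}(x^*,\mathbb Rw)\le\varepsilon\|x^*\|. \tag{10}$$
By averaging over the coins, it suffices to show that a deterministic protocol violating (a) or (b) achieves (10) with probability less than $1/10$.

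### 3.2 The solution is a weighted sum of the chain

Put $\rho=r^4$ and $s_J=\sum_{l\ge0}\rho^lx_{J+2l}$. Since $s_{J+1}=W_{J+1}s_J$, all the $s_J$ have the same norm $\nu$. Solving $x^*=e+rQx^*$ gives
$$x^*=(s_0,\ rs_1,\ r^2s_1,\ r^3s_2),\qquad\text{so}\qquad\|x^*\|\le2\nu.$$

We need a lower bound on $\nu$. Expanding $\|s_0-e_1\|^2=\rho^2\nu^2$ gives
$$(1-\rho^2)\nu^2=1+2\sum_{l\ge1}\rho^l\langle e_1,x_{2l}\rangle.$$

We claim that $\mathbb E\langle e_1,x_{2l}\rangle^2\le2l/n$. This is trivial for $l>n/2$. Otherwise, run the Arnoldi process for the Haar matrix $O=VU$ from $f_1=e_1$, obtaining orthonormal vectors $f_1,\dots,f_l$. The unit vector $x_{2l}=O^le_1$ lies in the span of $Of_1,\dots,Of_l$. Given its predecessors, each $Of_i$ is a uniform unit vector in a subspace of dimension at least $n/2$. So $\mathbb E\langle e_1,Of_i\rangle^2\le2/n$, and the claim follows.

Markov's inequality now gives
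$$\Pr\big[(1-\rho^2)\nu^2<\tfrac12\big]\le4\sum_{l\ge1}\rho^l\sqrt{2l/n}=O(k^{3/2}/\sqrt n). \tag{11}$$

### 3.3 A good output predicts distant vectors of the chain

Let $\Lambda=k\ln(1/\varepsilon)=L/\sqrt8$ and $a=\lfloor\Lambda/40\rfloor$. Then $\rho^{-a}\le e^{8a/k}\le\varepsilon^{-1/5}$.

Let $\iota=0$ if Alice outputs and $\iota=1$ if Bob does, and put $J=\iota+2a$. Block $\iota+1$ of $x^*$ equals
$$r^\iota(u+\rho^as_J),\qquad\text{where } u=\sum_{l<a}\rho^lx_{\iota+2l}.$$
Let $P$ be the orthogonal projection onto the span of $u$ and block $\iota+1$ of $w$. It has rank at most 2. If (10) holds, then
$$\|s_J-Ps_J\|\le2r^{-1}\varepsilon^{4/5}\nu\le\nu/3.$$

The terms of $s_J$ with $l\ge\lceil k\rceil$ sum to a vector of norm $\rho^{\lceil k\rceil}\nu\le e^{-4}\nu<\nu/6$. So (10) implies
$$\frac\nu2\le\sum_{l<\lceil k\rceil}\rho^l\|Px_{J+2l}\|\le(1-\rho^2)^{-1/2}\Big(\sum_{l<\lceil k\rceil}\|Px_{J+2l}\|^2\Big)^{1/2}.$$
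Outside the event in (11), success therefore forces
$$\sum_{l<\lceil k\rceil}\|Px_{J+2l}\|^2\ge\frac18. \tag{12}$$

Every index $M=J+2l$ in this sum lies in $[\Lambda/25,\Lambda]$, and $W_{M+1}$ is the matrix of the party that outputs. So $P$ is a function of the transcript, $x_0,\dots,x_{M-1}$ and $W_{M+1}$.

Suppose the protocol has $C\le2^{-14}n\Lambda/25$ bits, or has fewer than $\Lambda/25$ messages. Then Theorem 4 applies to each vector of an orthonormal basis of the range of $P$. By (11), (12) and Markov's inequality, the success probability is
$$O\!\left(\frac{\Lambda^{3/2}}{\sqrt n}+\Lambda e^{-\Lambda/1500}+\Lambda^2\Big(\frac\Lambda n+\frac C{n^2}\Big)^{1/4}\right).$$

A protocol violating (a) or (b) meets one of the two suppositions when $c$ is small, and it has $C\le cd^2/L^8$. Since $\kappa\ge K$ and $d\ge KL^9$, the displayed bound is below $1/10$ for large $K$ and small $c$. ∎

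**Proof of Corollary 3.** We have
$$(Q+Q^\top)y=(y_4+U^\top y_2,\ Uy_1+y_3,\ y_2+V^\top y_4,\ Vy_3+y_1).$$
So in both hard instances Alice knows the first $2n$ rows of $A$, and Bob knows the rest.

A $p$-pass algorithm with $S$ bits of memory yields a protocol with at most $2p$ messages of $S$ bits each. If $p<cL/2$ and $S\le d^2/L^9$, this contradicts the bound (b) just proved for these instances. For a data matrix, stream the rows of $A_1^{1/2}$ and then those of $A_2^{1/2}$.

For part (b) of the corollary, the owner of the queried row sends the answer, and bound (a) applies. ∎

**Finite inputs.** Real-valued inputs are not essential. Round each $A_i$ to $\tilde A_i$ with spectral error at most $\delta$, and use $(1-4\delta)(\tilde A_i+\delta I)$, where $\delta\ll\varepsilon/\kappa$ is a power of two. The promises hold with $2\kappa$, and the target direction moves by $O(\kappa\delta)$. So for $\varepsilon\le1/20$, Theorem 1 also holds for entries of $O(\log(d/\varepsilon))$ bits.

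## 4. Proof of Theorem 2

We run Nesterov's method with $O(1)$ bits per coordinate per step. Rounding errors are shaped by fourth-order sigma–delta quantization [15], which keeps momentum from amplifying them.

In Lemmas 8 and 9, the parties hold symmetric matrices $H_1,H_2$ with $\|H_i\|\le1$ and $I/\kappa\preceq H:=H_1+H_2\preceq I$. Implied constants may depend on a fixed $\theta\in(0,1/2)$.

**Lemma 8.** Given a public $b$, the parties can agree on a vector $\hat x=\psi(H)b+\zeta$ using $O(\sqrt\kappa)$ messages of $O(d)$ bits. Here $\psi$ is a fixed function with $|\lambda\psi(\lambda)-1|\le\theta$ on $[1/\kappa,1]$. With $X=\|H^{-1}b\|$, the error satisfies
$$\|\zeta\|\le\theta X\ \text{ always},\qquad \mathbb E\langle v,\zeta\rangle^2\le\theta^2X^2/d\ \text{ for every unit } v.$$

*Proof.* **The protocol.** Let $k=\sqrt{2\kappa}$, $\beta=(k-1)/(k+1)$ and $u_0=u_{-1}=0$. Iterate
$$y_t=(1+\beta)u_t-\beta u_{t-1},\qquad u_{t+1}=y_t+b-g_t^1-g_t^2.$$
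Put $\delta_t=\alpha d^{-1/2}\max_{s\le t}\|y_s\|$, for a constant $\alpha$ chosen below. Party $i$ forms
$$H_iy_t-4r^i_{t-1}+6r^i_{t-2}-4r^i_{t-3}+r^i_{t-4}$$
and rounds each coordinate, independently and without bias, to an adjacent multiple of $\delta_t$. It sends the result $g_t^i$ and stores the rounding error as $r^i_t$. Errors with negative index are zero. If $\delta_t=0$, the vector is zero and needs no rounding.

Thus $g_t^i=H_iy_t+(\nabla^4r^i)_t$, where $\nabla$ is the backward difference. The integer vector $g_t^i/\delta_t$ has norm at most $(\alpha^{-1}+16)\sqrt d$. There are $2^{O(d)}$ such vectors, so it takes $O(d)$ bits.

**The scalar recurrence.** Consider an eigenvalue $\lambda\in[2/k^2,1)$; the case $\lambda=1$ follows by continuity. The characteristic polynomial is $\omega^2-(1+\beta)(1-\lambda)\omega+\beta(1-\lambda)$. Its roots $\omega,\bar\omega$ satisfy
$$|\omega|^2=\beta(1-\lambda),\qquad|1-\omega|^2=\lambda,$$
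$$(\operatorname{Im}\omega)^2=\tfrac{(1+\beta)^2}4(1-\lambda)(\lambda-k^{-2})\ge|\omega|^2\lambda/2.$$
The impulse response is $\phi_t=\operatorname{Im}(\omega^{t+1})/\operatorname{Im}\omega$ for $t\ge0$, and $\phi_t=0$ for $t<0$.

Without rounding, the initial error is multiplied after $t$ steps by $E_t=\omega^t+\bar\omega(1-\omega)\phi_{t-1}$. The relations above give $|E_t|\le3\beta^{t/2}$.

Rounding adds to $u_{t+1}$ the vector
$$\zeta_{t+1}=-\sum_{s=0}^t(\nabla^4\phi)_s(H)\,(r^1_{t-s}+r^2_{t-s}).$$
For $s\ge4$,
$$|(\nabla^4\phi)_s|\le\frac{|\omega|^{s-3}|1-\omega|^4}{|\operatorname{Im}\omega|}\le\sqrt2\,\lambda^{3/2}(1-\lambda)^{(s-4)/2}=O(s^{-3/2}),$$
uniformly in $\lambda$. Also $|\phi_s|\le s+1$. Hence $\sum_s\|(\nabla^4\phi)_s(H)\|\le\Gamma$ for an absolute constant $\Gamma$.

**The error.** Stop at a time $T=O(k)$ with $3\beta^{T/2}\le\theta$. Output $u_T$, and let $\psi(\lambda)=(1-E_T)/\lambda$.

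Let $Y=\max_{t\le T}\|y_t\|$. Then $\|\zeta_t\|\le2\Gamma\alpha Y$ and $\|u_t\|\le4X+2\Gamma\alpha Y$, so $Y\le12X+6\Gamma\alpha Y$. With $\alpha=\theta/(48\Gamma)$ we get $Y\le24X$ and $\|\zeta_T\|\le\theta X$.

Independent unbiased rounding gives $\mathbb E\langle v,r_t^i\rangle^2\le(24\alpha X)^2\|v\|^2/d$ for every fixed $v$. The last claim follows by Minkowski's inequality. ∎

**Lemma 9.** Let $X>0$ be public. Let $b_0=0,b_1,b_2,\dots$ be public vectors, possibly chosen adaptively, with $\|H^{-1}(b_s-b_{s-1})\|\le X2^{-s}$. The parties can agree on vectors $u_s$ with $\|u_s-H^{-1}b_s\|\le\theta X2^{-s}$. Each step costs $O(d\sqrt\kappa)$ bits and $O(\sqrt\kappa)$ messages.

*Proof.* Let $\theta'=\theta/9$. Maintain public vectors $f_s^i$ with $\|f^i_s-H_iu_s\|\le\theta'X2^{-s}/(4\kappa)$, starting from $u_0=f_0^i=0$.

At step $s$, apply Lemma 8 with parameter $\theta'$ to $b'=b_s-f_{s-1}^1-f_{s-1}^2$. Add the result to $u_{s-1}$ to get $u_s$.

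The vector $u_{s-1}+H^{-1}b'$ is within $\theta'X2^{-s}$ of $H^{-1}b_s$, and $\|H^{-1}b'\|\le4X2^{-s}$. So the total error is at most $9\theta'X2^{-s}$.

Finally, $\|H_iu_s-f_{s-1}^i\|=O(X2^{-s})$. Updating $f^i$ therefore takes one message of $O(d\log(2\kappa))$ bits. ∎

### Linear systems

One call to Lemma 8 with $\theta=1/8$ gives $X=4\|\hat x\|$, which lies between $3$ and $5$ times $\|A^{-1}b\|$. Then run Lemma 9 with $b_s=b$ for $O(\log(1/\varepsilon))$ steps.

### Eigenvectors

We use shift-and-invert, as in [1, 16], with a noisy power method in the spirit of [17]. Maintain public numbers $\mu,\Delta$ such that
$$\Delta\le D:=\mu-\lambda_1\le2\Delta,$$
starting from $\mu=2$ and $\Delta=1$. Let $B=(\mu I-A)^{-1}$. Lemmas 8 and 9 apply to $H_i=(\mu I/2-A_i)/2$, with condition bound $2/\Delta$ and $H^{-1}=2B$.

**A trial.** Draw a public uniform unit vector $w_0$. For $s<S=O(\log d)$, compute $w_{s+1}=\tilde Bw_s+\zeta_s\approx Bw_s$ by Lemma 8, where $\tilde B=\psi(H)/2$ and $\theta\le1/200$ is a small constant. Record the largest ratio $\varrho=\|w_{s+1}\|/\|w_s\|$ and the corresponding $w=w_s/\|w_s\|$.

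We always have $\varrho\le1.01/D$. We claim that the failure event $\mathcal E=\{\varrho<0.98/D\}$ has probability at most $1/2$.

Let $\gamma\ge0.99/D$ be the eigenvalue of $\tilde B$ on $p_1$. Then
$$\langle p_1,w_0\rangle=\gamma^{-S}\langle p_1,w_S\rangle-\sum_{s<S}\gamma^{-s-1}\langle p_1,\zeta_s\rangle.$$
On $\mathcal E$ we have $\|w_s\|\le(0.98/D)^s$ for all $s\le S$. Applying Lemma 8 conditionally on each $w_s$ gives
$$\mathbb E\big[|\langle p_1,w_0\rangle|\mathbf 1_{\mathcal E}\big]\le0.99^S+100\theta/\sqrt d.$$
With probability at least $3/4$, $|\langle p_1,w_0\rangle|$ exceeds an absolute constant times $d^{-1/2}$. Markov's inequality proves the claim for small $\theta$ and large enough $S$.

**Finding the shift.** At each stage, take the best of $\lceil K'\log(2+\Delta\kappa)\rceil$ trials, where $K'$ is a large constant. Stop if $\Delta\le1/(200\kappa)$. Otherwise set
$$\mu\leftarrow\mu-\frac1{2\varrho},\qquad\Delta\leftarrow\frac1{3\varrho}.$$
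If some trial succeeded, this multiplies $D$ by a factor in $[0.48,0.51]$ and preserves the invariant.

Since $D$ decreases geometrically, the total failure probability is at most $1/10$ for large $K'$. The number of $O(d)$-bit messages is
$$\sum_{\text{stages}}O\big(\Delta^{-1/2}\log(2+\Delta\kappa)\log d\big)=O(\sqrt\kappa\log d).$$
We abort any run that exceeds its budget.

**Refinement.** At the last stage, $\Delta=\Omega(1/\kappa)$ and $D\le1/(100\kappa)$. So all eigenvalues of $DB$ other than the top eigenvalue $1$ are at most $1/100$. The recorded $w$ has $\|DBw\|\ge0.97$. Hence $\|w-p_1\|\le1/2$ for a suitable sign of $p_1$.

Run Lemma 9 with $X=6/\Delta$, $\theta=1/100$, $b_1=w$ and $b_{s+1}=u_s/\|u_s\|$. We show by induction that $\|b_s-p_1\|\le2^{-s}$.

This bound, up to index $s$, implies the hypothesis of Lemma 9 at step $s$. It then places $Du_s/2$ within $(0.01+6\theta)2^{-s}$ of $\langle b_s,p_1\rangle p_1$, where $\langle b_s,p_1\rangle\ge7/8$. Normalizing gives
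$$\|b_{s+1}-p_1\|\le\tfrac{16}7\cdot0.07\cdot2^{-s}\le2^{-s-1}.$$
So $O(\log(1/\varepsilon))$ steps suffice. ∎

## 5. What remains open

Theorem 1 requires $d\ge KL^9$. I have not proved an $\Omega(d\sqrt\kappa)$ bound all the way up to $\sqrt\kappa\approx d$. For eigenvectors at constant accuracy, the bounds $\Omega(d\sqrt\kappa)$ and $O(d\sqrt\kappa\log d)$ differ by a factor of $\log d$. All the bounds here count bits, so they do not subsume the results of [7–11], which allow real-valued answers.
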